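\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\p}{\mathbf{p}}

\begin{document}
\title{Logarithmic commensurability for attractors with arbitrary overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper asks how far a self-similar subset of the line determines the iterated function systems (IFSs) that generate it, when no separation condition is imposed. Under the strong separation condition, the set is known to determine the rational span of the logarithms of the contraction ratios. We show that this rigidity survives arbitrary overlaps. If two orientation-preserving IFSs, neither containing a superfluous map, have the same attractor, and its dimension lies strictly between $0$ and $1$, then their ratios generate commensurable groups and their coefficients generate the same field. No Diophantine or genericity assumption is made. The result follows from a theorem on local affine symmetries of graph-directed attractors, proved by estimating the arithmetic heights of gap endpoints. We also give a criterion for an overlapping graph-directed attractor not to be self-similar.
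\end{abstract}

\maketitle

\section{Introduction}

By a \emph{standard iterated function system} (IFS) we mean a finite set $\Phi$ of maps $\varphi(x)=\rho_\varphi x+b_\varphi$ of $\R$ with $0<|\rho_\varphi|<1$. Exactly one non-empty compact set $K$ satisfies
\begin{equation}\label{att}
K=\bigcup_{\varphi\in\Phi}\varphi(K),
\end{equation}
see \cite{Hut}. We call $K$ the \emph{attractor} of $\Phi$, and say that $\Phi$ \emph{generates} the self-similar set $K$. The IFS is \emph{positive} if every $\rho_\varphi$ is positive. Its \emph{ratio group} $\Gamma(\Phi)$ is the multiplicative group generated by the numbers $|\rho_\varphi|$, and $\LL(\Phi)$ is the field generated over $\Q$ by all the $\rho_\varphi$ and $b_\varphi$. For a subgroup $\Gamma$ of $(0,\infty)$ we put
\[
\Gamma^{\Q}=\{c>0:\ c^m\in\Gamma\text{ for some integer }m\ge1\}.
\]
Two finitely generated groups are \emph{commensurable} if their intersection has finite index in both, or equivalently if $\Gamma_1^\Q=\Gamma_2^\Q$.

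The \emph{strong separation condition} (SSC) asks that the union in \eqref{att} be disjoint. The \emph{open set condition} (OSC) asks for a non-empty open set that contains its images under $\Phi$, these being disjoint; if it can be taken convex we have the \emph{convex open set condition} (COSC). Without such conditions some maps may be superfluous. We call $\varphi\in\Phi$ \emph{essential} if $K$ is not covered by its images under the other maps, and we call $\Phi$ \emph{irredundant} if all its maps are essential. This is a normalisation rather than a separation condition, since every IFS contains an irredundant one with the same attractor.

We also use \emph{graph-directed} IFSs (GD-IFSs) \cite{MW}. Here $(V,E)$ is a finite strongly connected directed graph, and each edge $e$, running from $\alpha(e)$ to $\omega(e)$, carries a contracting similarity $S_e(x)=\rho_ex+b_e$. The attractors are the non-empty compact sets with
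\begin{equation}\label{gd}
F_v=\bigcup_{\alpha(e)=v}S_e(F_{\omega(e)})\qquad(v\in V).
\end{equation}
For a path $\e=e_1\cdots e_n$ we write $S_\e=S_{e_1}\circ\cdots\circ S_{e_n}$ and $\rho_\e=\rho_{e_1}\cdots\rho_{e_n}$. The empty path is allowed, and a \emph{circuit} is a non-empty closed path. Standard IFSs are the case of one vertex.

The inverse problem for these systems is to decide what an attractor reveals about the IFSs that generate it. Its basic principle is \emph{logarithmic commensurability}. Feng and Wang \cite{FW} showed that if a homogeneous IFS satisfies the OSC and its attractor $K$ has dimension less than $1$, then any similarity mapping $K$ into itself has ratio, up to sign, a rational power of the common ratio. Elekes, Keleti and M\'ath\'e \cite[Theorem 4.9]{EKM} treated unequal ratios under the SSC, and Zhang \cite{Z} recovered the rational span of the logarithms of the ratios from the gap lengths of a strongly separated set. The related embedding conjecture of Feng, Huang and Rao \cite{FHR} has been studied under the SSC or the OSC, with restrictions on dimensions or ratios, in \cite{FX,AHW,SU}. Ma \cite{Ma} compares the two separation conditions for IFSs with a common attractor.

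For graph-directed attractors, Boore and Falconer \cite{BF}, and then Falconer, Hu and Zhang \cite{FHZ}, used gap lengths to show that certain attractors are not self-similar. The `ratio analysis' of \cite{FHZ} needs the COSC for both of the systems being compared, and that paper points to the inverse problem as one of the obstacles to relaxing separation. The difficulty is that the arguments above rely on a small ball meeting only boundedly many pieces of comparable size. With overlaps there is no such bound, and distinct pieces may be extremely close together.

We remove separation altogether, and prove the following (Theorem \ref{main}).

\smallskip
\emph{Let $K\subset\R$ satisfy $0<\dim_HK<1$. Any two positive irredundant IFSs that generate $K$ have commensurable ratio groups, and their coefficients generate the same field.}
\smallskip

The ratios, the translations and the overlaps are arbitrary. In particular, the rank of the ratio group is an invariant of the set, and it bounds from below the number of maps in any positive generating IFS. The result is deduced from a theorem on the local affine symmetries of graph-directed attractors (Theorem \ref{local}).

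The proof starts, as in \cite{FW,BF,FHZ}, from endpoints and gaps. At an endpoint of a gap, the attractor is exactly a finite union of copies of its own end, whatever the overlaps. A local symmetry of ratio $c$ therefore gives an identity between two such unions. Scalings commute, so iterating this identity $k$ times produces the factor $c^k$ from only polynomially many copies; a similar count appears in \cite{FHR,FX}. As the dimension is less than $1$, the resulting union has a gap whose relative length is at least a fixed negative power of $k$. An endpoint of this gap expresses $c^k$, modulo the ratio group, by two words of length $O(\log k)$. A height estimate shows this to be impossible unless $c$ is commensurable with the given ratios.

Three things are not proved here. We say nothing about superfluous maps, that is, about self-embeddings whose image has empty relative interior. We do not show that the rational exponents are non-negative, as they are under the SSC. Finally, reflections are allowed freely in one of the two systems being compared, but only partly in the other (Remark \ref{refl}).

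The paper is arranged as follows. Section \ref{S2} describes an attractor near the endpoints of its gaps. Section \ref{S3} develops ratio analysis without separation and proves the key cancellation result, Proposition \ref{cancel}. Section \ref{S4} contains the main theorems, a criterion for an overlapping graph-directed attractor not to be self-similar, and examples. The height estimate is proved in the Appendix.

\section{Gap endpoints and germs}\label{S2}

\subsection{Gap endpoints}

In Sections \ref{S2} and \ref{S3} we fix a GD-IFS with all $\rho_e>0$, whose attractors have more than one point and Hausdorff dimension less than $1$. Let $D$ be the largest of their diameters.

Each ball of radius $r\le1$ centred in $F_v$ contains a similar copy of $F_v$ that lies in $F_v$ and has ratio comparable with $r$. So $F_v$ has no isolated points, and by Falconer's theorem \cite[Theorem 4]{F89} its box and Hausdorff dimensions agree. Hence there are $\sigma\in(0,1)$ and $C_0$ such that
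\begin{equation}\label{cover}
\text{each $F_v$ is covered by at most $C_0\eta^{-\sigma}$ closed intervals of length $\eta$}
\end{equation}
for all $0<\eta<1$. In particular, $F_v$ is nowhere dense.

Let $\Gamma$ be the group generated by the ratios of the circuits. Two paths with the same initial and terminal vertices can be completed to circuits by the same path, so the quotient of their ratios lies in $\Gamma$. Let $\LL$ be the field generated by all the $\rho_e$ and $b_e$.

\begin{definition}
An edge $e$ is a \emph{left edge} if $S_e(\min F_{\omega(e)})=\min F_{\alpha(e)}$. A \emph{left path} or \emph{left circuit} is one made of left edges. The system satisfies condition (L) if some vertex lies on every left circuit. \emph{Right edges} and condition (R) are defined in the same way, using maxima.
\end{definition}

Both conditions hold trivially for a positive standard IFS. In general, at least one left edge leaves each vertex, so a left path from $v$ can be continued until it repeats a vertex. Thus left circuits exist, and $\min F_v$ is the image under a path of the fixed point of a circuit. It follows that $\min F_v\in\LL$, and likewise $\max F_v\in\LL$.

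A point $a$ of a set $F$ is \emph{exposed on the left with width} $\lambda>0$ if $(a-\lambda,a)\cap F=\emptyset$. Points exposed on the right are defined similarly. Both kinds are dense in $F_v$, since $F_v$ is compact and nowhere dense.

\begin{lemma}\label{short}
Let $a\in F_u$ be exposed on the left with width $\lambda$. If $\e$ is a path from $u$ with $\rho_\e D<\lambda$ and $a\in S_\e(F_{\omega(\e)})$, then
\[
a=S_\e(\min F_{\omega(\e)}).
\]
In particular $a\in\LL$.
\end{lemma}

\begin{proof}
The point $S_\e(\min F_{\omega(\e)})$ belongs to $F_u\cap(a-\lambda,a]=\{a\}$. Such paths $\e$ exist, by iterating \eqref{gd}.
\end{proof}

\subsection{Germs}

For $X,Y\subset\R$ put $XY=\{xy:x\in X,\ y\in Y\}$. We write $X\approx Y$ if $X\cap[0,\delta]=Y\cap[0,\delta]$ for some $\delta>0$. Then also $TX\approx TY$ for every finite set $T\subset(0,\infty)$.

From now on assume (L), fix a vertex $o$ that lies on every left circuit, and put
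\[
K=F_o-\min F_o.
\]

\begin{lemma}\label{germ}
If $a\in F_u$ is exposed on the left, then $F_u-a\approx UK$ for some finite non-empty set $U$ of ratios of paths from $u$ to $o$.
\end{lemma}

\begin{proof}
Put $K_v=F_v-\min F_v$. Choose $n$ so large that Lemma \ref{short} applies to the paths of length $n$. The pieces $S_\e(F_{\omega(\e)})$ of this length that do not contain $a$ are at a positive distance from it. The others have $a$ as their minimum. Hence
\[
F_u-a\approx\bigcup_\e\rho_\e K_{\omega(\e)},
\]
where the union is over the paths of length $n$ whose pieces contain $a$. For the same reason, $K_v\approx\bigcup_e\rho_eK_{\omega(e)}$, where $e$ runs over the left edges leaving $v$. Substitute this relation repeatedly into every term whose vertex is not $o$. By (L), a left path that avoids $o$ cannot repeat a vertex, so the process stops after at most $\#V$ rounds.
\end{proof}

If (R) holds with a vertex $o'$, put $K'=\max F_{o'}-F_{o'}$. Reflecting the system shows that, for $a\in F_u$ exposed on the right, we have $a-F_u\approx UK'$, where $U$ is a finite non-empty set of ratios of paths from $u$ to $o'$. Such points also lie in $\LL$.

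\begin{definition}
An affine map $f(x)=cx+\tau$ with $c\ne0$ is a \emph{local symmetry} of a set $F$ if there is an open interval $J$ meeting $F$ with
\[
f(F\cap J)=F\cap f(J).
\]
\end{definition}

\begin{lemma}\label{identity}
Let $f(x)=cx+\tau$ be a local symmetry of $F_u$. Then $c,\tau\in\LL$. Moreover:

$(i)$ if $c>0$, then $cUK\approx U'K$ for some finite non-empty sets $U,U'\subset\Gamma$;

$(ii)$ if $c<0$ and \emph{(R)} holds, then $c^2UK\approx U'K$ for some such sets.
\end{lemma}

\begin{proof}
The set $F_u\cap J$ contains infinitely many exposed points, and $f$ maps them to exposed points of $F_u$. So $f$ maps two distinct elements of $\LL$ into $\LL$, and therefore $c,\tau\in\LL$.

Let $a\in F_u\cap J$ be exposed on the left. If $c>0$, then $f(a)$ is also exposed on the left, and $c(F_u-a)\approx F_u-f(a)$. Lemma \ref{germ} gives $cUK\approx U'K$, where $U$ and $U'$ consist of ratios of paths from $u$ to $o$. These lie in one coset of $\Gamma$, and dividing by one of them proves $(i)$.

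If $c<0$, then $f$ interchanges the two kinds of exposed points. Using one point of each kind in $J$, we obtain
\[
|c|U_1K\approx U_2K',\qquad |c|U_3K'\approx U_4K.
\]
Here $U_1,U_4$ consist of ratios of paths from $u$ to $o$, and $U_2,U_3$ of ratios of paths from $u$ to $o'$. Hence
\[
c^2U_1U_3K\approx|c|U_2U_3K'\approx U_2U_4K.
\]
The sets $U_1U_3$ and $U_2U_4$ lie in one coset of $\Gamma$, which proves $(ii)$.
\end{proof}

\section{Ratio analysis without separation}\label{S3}

We now show that an identity as in Lemma \ref{identity} forces commensurability.

Translating each $F_v$ changes neither the ratios nor the left edges, so in this section we assume that $\min F_v=0$ for all $v$. Then $K=F_o$, every $b_e=S_e(0)$ is non-negative, and $e$ is a left edge exactly when $b_e=0$. Not every edge is a left edge, as the attractors are not singletons. Put
\[
b=\min\{b_e:b_e>0\},\qquad Y_v=F_v\cap[b,D].
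\]
For a left path $\p$ from $o$ we have $S_\p(x)=\rho_\p x$, so
\begin{equation}\label{incl}
\rho_\p F_{\omega(\p)}\subset K.
\end{equation}
A coding of a non-zero point of $K$ has a first edge that is not a left edge. Consequently
\begin{equation}\label{decomp}
K\setminus\{0\}=\bigcup_\p\rho_\p Y_{\omega(\p)},
\end{equation}
where $\p$ runs over all left paths from $o$, including the empty one. We also fix the ratio $\varrho$ of a left circuit based at $o$, so that $\varrho K\subset K$.

For a finite set $P\subset(0,\infty)$, let $P^k$ be the set of products of $k$ elements of $P$. It has at most $(k+1)^{\#P}$ elements.

\begin{lemma}\label{iterate}
Let $M>1$, and let $P,Q\subset[1/M,M]$ be finite and non-empty. If $PK$ and $QK$ agree on $[0,\delta]$, then $P^kK$ and $Q^kK$ agree on $[0,M^{-k}\delta]$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Let $0\le j<k$ and $s\in P^jQ^{k-1-j}$. The sets $sPK$ and $sQK$ agree on $[0,s\delta]$, which contains $[0,M^{-k}\delta]$. Taking the union over $s$ shows that $P^{j+1}Q^{k-1-j}K$ and $P^jQ^{k-j}K$ agree on the latter interval. Now let $j$ run from $0$ to $k-1$.
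\end{proof}

The next lemma is the quantitative use of the assumption on the dimension.

\begin{lemma}\label{gap}
Let $M>1$, let $P\subset[1/M,M]$ be finite and non-empty, and let $0<\delta\le\max K$. Put $t_k=\varrho M^{-k}\delta/2$. There is a constant $A$ such that, for all large $k$, the set $P^kK$ has a point
\[
z_k\in(t_k,\,M^{-k}\delta]
\]
that is exposed on the left with width $t_kk^{-A}$, where $z_k-t_kk^{-A}\ge t_k$.
\end{lemma}

\begin{proof}
Write $t=t_k$. The constants $C,A_1,A_2$ below do not depend on $k$.

By \eqref{decomp}, the set $P^kK\cap[t,2t]$ is covered by those sets $sY_v$ that meet $[t,2t]$, where $s=p\rho_\p$, $p\in P^k$, and $\p$ is a left path from $o$ to $v$. For such a set we have
\[
t/D\le s\le 2t/b.
\]
Since $p\le M^k$, this gives $\rho_\p\ge\varrho\delta M^{-2k}/(2D)$, so $\p$ has length at most $Ck$. The ratio $\rho_\p$ depends only on how often each edge is used. So for large $k$ the number of pairs $(s,v)$ that occur is at most
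\[
\#V\,(k+1)^{\#P}(Ck+1)^{\#E}\le k^{A_1}.
\]

Put $\eta=k^{-(A_1+1)/(1-\sigma)}$. By \eqref{cover}, the set $P^kK\cap[t,2t]$ is covered by $N\le C_0k^{A_1}\eta^{-\sigma}$ closed intervals, each of length at most $2t\eta/b$. For large $k$ we have $N\le k^{A_2}$, and the total length of these intervals is at most
\[
\frac{2C_0}{b}\,k^{A_1}\eta^{1-\sigma}\,t=\frac{2C_0}{bk}\,t\le\frac t2 .
\]
Their complement in $(t,2t)$ has at most $N+1$ components. It therefore contains an open interval $(y,y+\lambda)$ with $\lambda=tk^{-A}$, where $A=A_2+1$. This interval misses $P^kK$.

It remains to find a point of $P^kK$ not far to its right. Fix $p\in P^k$. The geometric sequence $p\varrho^j\max K$, $j\ge0$, lies in $P^kK$, and its first term is at least $M^{-k}\delta=2t/\varrho$. So one of its terms lies in $(2t,2t/\varrho]$. The point
\[
z_k=\min\big(P^kK\cap[y+\lambda,\infty)\big)
\]
has the required properties.
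\end{proof}

\begin{proposition}\label{cancel}
Let $U,U'\subset\Gamma$ be finite and non-empty, and let $c>0$. If $cUK\approx U'K$, then $c\in\Gamma^\Q$.
\end{proposition}

\begin{proof}
Suppose not. Then $\log c$ is not in the rational span of $\log\Gamma$. Let $G$ be the group generated by $c$ and all the $\rho_e$. There is a homomorphism $\chi:G\to(\R,+)$ that vanishes on $\Gamma$ and has $\chi(c)=1$. The number $\chi(\rho_\p)$ depends only on the initial and terminal vertices of the path $\p$, so it is bounded over all paths.

Put $P=cU$ and $Q=U'$. Choose $M>1$ with $P\cup Q\subset[1/M,M]$, and choose $0<\delta\le\max K$ such that $PK$ and $QK$ agree on $[0,\delta]$. For large $k$, take $z=z_k$ and $t=t_k$ from Lemma \ref{gap}. By Lemma \ref{iterate}, the point $z$ belongs to both $P^kK$ and $Q^kK$, and in both it is exposed on the left with width $tk^{-A}$. By \eqref{decomp} we can write
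\begin{equation}\label{two}
z=p\,\rho_\p\,y=q\,\rho_{\p'}\,y',
\end{equation}
where $p\in P^k$, $q\in Q^k$, the paths $\p,\p'$ are left paths from $o$, and $y\in Y_{\omega(\p)}$, $y'\in Y_{\omega(\p')}$.

Put $s=p\rho_\p$. Then $sF_{\omega(\p)}\subset P^kK$ by \eqref{incl}, and $s=z/y\le 2t/(\varrho b)$. So $y$ is exposed on the left in $F_{\omega(\p)}$, with width
\[
\frac{tk^{-A}}{s}\ge\frac{\varrho b}{2}\,k^{-A}.
\]
The same argument applies to $y'$. By Lemma \ref{short}, there is $n=O(\log k)$, $n\ge2$, such that each of $y$ and $y'$ has the form
\[
S_{e_1\cdots e_n}(0)=\sum_{j=1}^n\rho_{e_1}\cdots\rho_{e_{j-1}}b_{e_j}.
\]
This is the value, at the fixed numbers $\rho_e,b_e$, of an integer polynomial of degree at most $n$ whose coefficients have absolute values summing to $n$.

By \eqref{two}, the quotient $\gamma=y'/y=p\rho_\p/(q\rho_{\p'})$ lies in $G$. The height estimate, Proposition \ref{height} in the Appendix, gives
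\[
|\chi(\gamma)|=O(n\log n)=O(\log k\,\log\log k).
\]
On the other hand $\chi(p)=k$ and $\chi(q)=0$, so $\chi(\gamma)=k+O(1)$. For large $k$ this is a contradiction.
\end{proof}

\section{Criteria for an IFS to generate a given attractor}\label{S4}

We begin with the general statement.

\begin{theorem}\label{local}
Consider a strongly connected GD-IFS on $\R$ with positive ratios and arbitrary overlaps, satisfying \emph{(L)} and \emph{(R)}. Suppose that its attractors have more than one point and Hausdorff dimension less than $1$. Let $\Gamma$ be the group generated by the ratios of its circuits, and $\LL$ the field generated by its coefficients. Then every local symmetry $f(x)=cx+\tau$ of an attractor $F_u$ satisfies
\[
|c|\in\Gamma^\Q,\qquad c,\tau\in\LL .
\]
For $c>0$, either one of \emph{(L)} and \emph{(R)} is enough.
\end{theorem}

\begin{proof}
Combine Lemma \ref{identity} with Proposition \ref{cancel}. If $c>0$ and only (R) holds, first reflect the system.
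\end{proof}

\begin{theorem}\label{main}
Let $K\subset\R$ be generated by a positive IFS $\Phi$, and suppose that $0<\dim_HK<1$.

$(i)$ Let $f(x)=cx+\tau$, $c\neq0$, be such that $f(K)$ is a subset of $K$ with non-empty interior relative to $K$. Then $|c|\in\Gamma(\Phi)^\Q$ and $c,\tau\in\LL(\Phi)$.

$(ii)$ Every standard IFS $\Psi$ that generates $K$ and is irredundant satisfies
\[
\Gamma(\Psi)\subset\Gamma(\Phi)^\Q,\qquad\LL(\Psi)\subset\LL(\Phi).
\]
In particular, $\Phi$ has at least $\operatorname{rank}\Gamma(\Psi)$ maps.

$(iii)$ If $\Phi$ and $\Psi$ both generate $K$, and both are positive and irredundant, then $\Gamma(\Phi)$ and $\Gamma(\Psi)$ are commensurable, and $\LL(\Phi)=\LL(\Psi)$.
\end{theorem}

\begin{proof}
$(i)$ There is an open interval $I$ meeting $K$ with $K\cap I=f(K)\cap I$. So $f$ is a local symmetry of $K$, with $J=f^{-1}(I)$. Apply Theorem \ref{local} to the one-vertex system $\Phi$.

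$(ii)$ Let $\psi\in\Psi$. As $\psi$ is essential, removing from $K$ its images under the other maps leaves a non-empty relatively open subset of $K$, and this subset lies in $\psi(K)$. So $(i)$ applies to $\psi$.

$(iii)$ Apply $(ii)$ in both directions.
\end{proof}

The bound $\dim_HK<1$ cannot be dropped, as the dyadic and triadic subdivisions of $[0,1]$ show. Commensurability cannot be improved to equality, since $\Phi$ and its second iterate have the same attractor.

An IFS has \emph{no exact overlaps} if distinct words of equal length give distinct maps. The exact overlaps theorem \cite{OAI,KK} states that the attractor of such an IFS on $\R$ has Hausdorff dimension $\min\{1,s\}$, where $\sum_\varphi|\rho_\varphi|^s=1$. We use it only in the next corollary.

\begin{corollary}
If two positive IFSs without exact overlaps have the same attractor $K$, and $0<\dim_HK<1$, then their ratio groups are commensurable and their coefficients generate the same field.
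\end{corollary}

\begin{proof}
For either IFS we have $\dim_HK=s$. If a map were not essential, the remaining maps would generate $K$. Their similarity dimension is smaller than $s$ and is an upper bound for $\dim_HK$, which is impossible. So both IFSs are irredundant, and Theorem \ref{main}$(iii)$ applies.
\end{proof}

\begin{remark}\label{refl}
Suppose that $\Phi$ contains a map with negative ratio. Parts $(i)$ and $(ii)$ of Theorem \ref{main} remain true in each of the following cases.

First, $K$ may be symmetric. Composing each decreasing map with the symmetry of $K$ gives a positive generating IFS, with the same ratio group and with coefficients in $\LL(\Phi)$.

Second, one of the two extreme points of $K$ may be fixed by no increasing map of $\Phi$. The sets $K$ and $-K$ are the attractors of a strongly connected two-vertex GD-IFS with positive ratios. Its circuit ratios lie in $\Gamma(\Phi)$ and its coefficients in $\LL(\Phi)$. One of its vertices has no left loop and one has no right loop, so (L) and (R) hold, and Theorem \ref{local} applies.

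In the remaining case a germ may involve both ends of $K$, and the iteration in Lemma \ref{iterate} is not available.
\end{remark}

\begin{example}
For $2/5<t\le1$, let $K_t$ be generated by
\[
\frac x5,\qquad\frac{x+t}7,\qquad\frac{x+8}9 .
\]
Its convex hull is $[0,1]$, and the hulls of the first two pieces overlap. The ratios have sum less than $1$, so $\dim_HK_t<1$. Each of the points $0$, $(1+t)/7$ and $1$ lies in just one piece, so the IFS is irredundant. Thus, for every such $t$, a positive IFS generating $K_t$ has at least three maps. Every irredundant generating IFS has its coefficients in $\Q(t)$, and its ratios have the form $\pm3^{q_1}5^{q_2}7^{q_3}$ with rational exponents.
\end{example}

We return to the question of \cite{BF,FHZ}: can a graph-directed attractor be generated by a standard IFS? In the next corollary the ratios of the GD-IFS may have either sign, and the standard IFS may overlap in any way.

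\begin{corollary}
Let $F_u$ be an attractor of a strongly connected GD-IFS on $\R$, with $0<\dim_HF_u<1$, and suppose that a positive standard IFS $\Psi$ generates $F_u$. Then $|\rho_\e|\in\Gamma(\Psi)^\Q$ for every circuit $\e$ based at $u$ such that $S_\e(F_u)$ has non-empty interior in $F_u$.

If the GD-IFS satisfies the COSC, then $|\rho_\e|\in\Gamma(\Psi)^\Q$ for all circuits. If in addition the numbers $|\rho_e|$, $e\in E$, are multiplicatively independent, then $\Psi$ has at least $\#E-\#V+1$ maps.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{main}$(i)$, applied to $\Psi$. Under the COSC, the interior of the convex hull of $S_\e(F_u)$ meets no other piece of the same length, so the first assertion applies to every circuit based at $u$. The ratios of these circuits generate the same group as the ratios of all circuits. If the $|\rho_e|$ are independent, the rank of this group is the dimension $\#E-\#V+1$ of the cycle space of the graph.
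\end{proof}

When (L) or (R) fails, the germs themselves can rule out self-similarity. The following criterion needs no separation, no restriction on signs and no bound on the dimension.

\begin{theorem}\label{crit}
Let $F\subset\R$ be compact and nowhere dense, with more than one point. Put $X_0=F-\min F$ and $X_1=\max F-F$, and suppose that $X_i\approx\varrho_iX_i$ with $0<\varrho_i<1$ for $i=0,1$. Suppose also that $F$ contains a sequence $a+xr^k$, $k\ge0$, where $a$ is an endpoint of a gap of $F$, $x\ne0$ and $0<r<1$. If $\log r/\log\varrho_0$ and $\log r/\log\varrho_1$ are both irrational, then no standard IFS generates $F$.
\end{theorem}

\begin{proof}
By reflection we may assume that $x>0$. Then $a$ is exposed on the left. Suppose that a standard IFS generates $F$. As in Lemma \ref{short}, every sufficiently small piece that contains $a$ has $a$ as its minimum. Hence
\[
F-a\approx U_0X_0\cup U_1X_1
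\]
for some finite sets $U_0,U_1\subset(0,\infty)$, one of which may be empty.

Let $\mathbb T_i=\R/(\log\varrho_i)\Z$. The set $U_iX_i$ is closed and nowhere dense, and $U_iX_i\approx\varrho_iU_iX_i$. So there is a closed nowhere dense set $N_i\subset\mathbb T_i$ such that a small $y>0$ belongs to $U_iX_i$ exactly when the class of $\log y$ belongs to $N_i$. Therefore, for all $k$ beyond some $k_0$, the image $g_k$ of $\log x+k\log r$ in $\mathbb T_0\times\mathbb T_1$ lies in
\[
(N_0\times\mathbb T_1)\cup(\mathbb T_0\times N_1).
\]
The closure $H$ of $\{g_k:k\ge k_0\}$ is a coset of a closed subgroup. By the irrationality assumptions, it projects onto each $\mathbb T_i$. A continuous surjective homomorphism of compact groups is open. So the preimages of $N_0$ and $N_1$ in $H$ are closed and nowhere dense in $H$, and they cannot cover $H$. This is a contradiction.
\end{proof}

\begin{example}
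For $0<t\le1$, consider the two-vertex system
\[
F_1=\frac{F_1}5\cup\frac{F_1+t}7\cup\frac{F_2+10}{11},\qquad
F_2=\frac{F_2}{13}\cup\frac{F_1+16}{17}.
\]
Both attractors have convex hull $[0,1]$, and the COSC fails for every $t$. The ratios at each vertex have sum less than $1$, so $F_1$ is Lebesgue null and hence nowhere dense. The two ends of $F_1$ satisfy the hypothesis of Theorem \ref{crit} with $\varrho_0=1/5$ and $\varrho_1=1/187$. The point $10/11$ is an endpoint of a gap, and $F_1$ contains $(10+13^{-k})/11$ for all $k\ge0$. Hence $F_1$ is not self-similar for any $t\in(0,1]$.
\end{example}

\section{Appendix}

Here we prove the height estimate used in Proposition \ref{cancel}. It is of a familiar kind in Diophantine geometry. We give a proof because the numbers involved may be transcendental.

For an integer polynomial $P$, let $\|P\|_1$ be the sum of the absolute values of its coefficients. We use the following facts about the absolute logarithmic Weil height $h$ of algebraic numbers \cite[Chapter 1]{BG}.
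\begin{itemize}
\item It is invariant under Galois conjugation, and $h(y/y')\le h(y)+h(y')$.
\item We have $h(P(y_1,\dots,y_q))\le\log\|P\|_1+\deg P\sum_ih(y_i)$.
\item A root of a non-zero integer polynomial $P$ in one variable has height at most $\log\|P\|_1$.
\item On a finitely generated torsion-free group of non-zero algebraic numbers, $h$ is bounded below by a positive multiple of the word length. Indeed, $h$ is a multiple of a weighted $\ell^1$-norm of the logarithmic embedding, and this embedding is injective with discrete image by Northcott's theorem.
\end{itemize}

\begin{proposition}\label{height}
Let $x=(x_1,\dots,x_q)\in\R^q$, let $G$ be a finitely generated subgroup of $(0,\infty)$, and let $\chi:G\to(\R,+)$ be a homomorphism. There is a constant $C$ with the following property. Let $n\ge2$, and let $P,Q\in\Z[X_1,\dots,X_q]$ have degree at most $n$ and satisfy $\|P\|_1,\|Q\|_1\le n$. If $Q(x)\neq0$ and $\gamma=P(x)/Q(x)\in G$, then
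\[
|\chi(\gamma)|\le Cn\log n .
\]
\end{proposition}

\begin{proof}
Let $G_0$ be the group of algebraic numbers in $G$. The quotient $G/G_0$ is torsion-free, so $G=G_0\times G_1$ for some subgroup $G_1$. Fix bases of $G_0$ and $G_1$, write $|\cdot|$ for word length, and write $\gamma=\gamma_0\gamma_1$ accordingly. It suffices to prove that $|\gamma_1|=O(n)$ and $|\gamma_0|=O(n\log n)$. All implied constants depend only on $x$ and $G$.

We may discard any $x_i$ equal to zero, and add the basis elements and their inverses to the list $x$. Let $L=\Q(x)$, and let $t=(t_1,\dots,t_m)$ be a transcendence basis of $L$ over $\Q$. If $m=0$, then $G_1$ is trivial, and the facts above give $|\gamma_0|=O(n)$. So assume that $m\ge1$.

\emph{Step 1: the transcendental part.} For each $j$, regard $L$ as a function field in one variable over $k_j=\Q(t_i:i\ne j)$. For non-zero $y\in L$, put
\[
d_j(y)=\sum_w\deg(w)\,|w(y)|,
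\]
where $w$ runs over the normalised valuations of $L/k_j$. A principal divisor has degree zero, so $d_j(y)$ is twice the degree of the pole divisor of $y$. It vanishes exactly when $y$ is algebraic over $k_j$; see \cite[Chapter 1]{St}.

For every $w$ we have $w(P(x))\ge-n\sum_i\max\{0,-w(x_i)\}$. Hence $d_j(P(x))\le n\sum_id_j(x_i)$, and similarly for $Q$. It follows that $d_j(\gamma)=O(n)$.

The values $w(g)$, over all $j$ and $w$, define a homomorphism from $G$ to a lattice of finite rank. An element of its kernel is algebraic over every $k_j$, and so, by the exchange property of transcendence bases, over $\Q$. Thus the kernel is $G_0$. The homomorphism is therefore injective on $G_1$, and $|\gamma_1|=O\big(\sum_jd_j(\gamma)\big)=O(n)$.

\emph{Step 2: the algebraic part.} Multiplying $Q$ by the monomial that represents $\gamma_1$, we get
\[
\gamma_0=P(x)/Q_1(x),\qquad \|Q_1\|_1\le n,\qquad\deg P,\ \deg Q_1\le N,
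\]
where $N$ is an integer with $n\le N=O(n)$. We shall specialise $t$ to a small integer point without making the denominator vanish.

Let $R$ be the integral closure of $\Z[t]$ in $L$, and fix a non-zero $\Delta\in\Z[t]$ with $\Delta x_i\in R$ for all $i$. The element $y=\Delta^NQ_1(x)$ of $R$ is non-zero. Its norm $W$ from $L$ to $\Q(t)$ is a non-zero element of $\Z[t]$, and $y$ divides $W$ in $R$.

Extend the valuation $-\deg$ from $\Q(t)$ to an algebraic closure. The finitely many conjugates of the $x_i$ have valuations bounded below, so every conjugate of $y$ has valuation at least $-O(N)$. Hence $\deg W=O(N)$. A non-zero polynomial of degree $d$ does not vanish on all of $\{0,\dots,d\}^m$. So there is $\xi\in\Z^m$, with coordinates $O(N)$, such that $\Delta(\xi)W(\xi)\ne0$.

Since $R$ is integral over $\Z[t]$, evaluation at $\xi$ extends to a ring homomorphism from $R$ to $\overline{\Q}$. As $\Delta(\xi)\neq0$, it extends further to a homomorphism
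\[
\theta:R[1/\Delta]\to\overline{\Q}.
\]
The ring $R[1/\Delta]$ contains all the $x_i$, and so contains $G$. Since $y$ divides $W$ and $W(\xi)\ne0$, we have $\theta(Q_1(x))\ne0$.

Each $\Delta x_i$ satisfies a fixed monic equation over $\Z[t]$. Evaluating this equation at $\xi$ shows that $\theta(x_i)$ is a root of a non-zero integer polynomial of bounded degree whose coefficients are at most $N^{O(1)}$ in absolute value. So $h(\theta(x_i))=O(\log N)$.

Finally, $\theta(\gamma_0)$ is a root of the minimal polynomial of $\gamma_0$, and so has the same height as $\gamma_0$. Therefore
\[
h(\gamma_0)\le h\big(P(\theta(x))\big)+h\big(Q_1(\theta(x))\big)=O(N\log N).
\]
This gives $|\gamma_0|=O(n\log n)$ and completes the proof.
\end{proof}

\end{document}
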